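\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,esint}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\cM}{\mathcal M}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cA}{\mathcal A}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dv}{div}

\title[Regular boundary points for quasiconvex integrals]{Existence and nonexistence of regular boundary points for minimizers of discontinuous quasiconvex integrals with general growth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the Dirichlet problem for non-degenerate quasiconvex functionals
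\[
\mathcal F(u)=\int_\Omega f(x,u,Du)\,dx
\]
with general growth, where $f$ is VMO in $x$ and continuous in $u$. We characterize the singular set of a minimizer by a normalized excess. If $f$ is strongly convex in the gradient, we prove that this set has dimension less than $n-1$, so that almost every boundary point is regular. Quasiconvexity does not suffice: on every smooth bounded domain there is a smooth, autonomous, strongly polyconvex problem with polynomial boundary datum whose unique minimizer has no regular boundary point.
\end{abstract}

\maketitle

\section{Introduction}

This paper asks whether minimizers of
\begin{equation}\label{F}
\mathcal F(u)=\int_\Omega f(x,u,Du)\,dx
\end{equation}
with regular Dirichlet data have regular points on $\partial\Omega$. Here $\Omega\subset\R^n$ is a bounded $C^1$ domain, $n\ge2$, and $u$ takes values in $\R^N$. The integrand is quasiconvex, grows like an $N$-function $\varphi$, and has vanishing mean oscillation (VMO) in $x$. Section~\ref{sec:ass} lists the hypotheses.

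\emph{Earlier work.} Interior partial regularity for quasiconvex integrals goes back to Evans \cite{Ev}. Partial H\"older continuity was proved for continuous coefficients by Foss and Mingione \cite{FM} and for VMO coefficients in \cite{BDHS}. General growth was treated in \cite{DLSV,GSS}. For boundary regularity criteria under power growth see \cite{Be} and its references. Our starting point is the theorem of Ok, Scilla and Stroffolini \cite[Theorem~1.1]{OSS}, for general growth and VMO coefficients. It states that $u$ is $C^{0,\alpha}$ near $x_0\in\partial\Omega$, for each $\alpha<1$, provided that
\begin{equation}\label{old}
\liminf_{r\to0}\fint_{\Omega_r(x_0)}|Du-(D_{\mathbf n}u)_{\Omega_r(x_0)}\otimes\mathbf n|\,dx=0,
\qquad
\limsup_{r\to0}\fint_{\Omega_r(x_0)}|D_{\mathbf n}u|\,dx<\infty,
\end{equation}
where $\Omega_r(x_0)=\Omega\cap B_r(x_0)$ and $\mathbf n$ is the normal at $x_0$.

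Such a criterion does not show that any boundary point is regular. Apart from special structures \cite{JM,DGK} and low dimensions (see the account in \cite{Be2}), regular boundary points have been obtained from fractional differentiability of $Du$. For monotone systems with $C^{0,\alpha}$ dependence on $x$, Mingione \cite{Mi} bounded the dimension of the singular set by $n-2\alpha$. Duzaar, Kristensen and Mingione \cite{DKM} proved that almost every boundary point is regular if $\alpha>\frac12$, and slightly below this threshold for quadratic growth. Kristensen and Mingione \cite{KM06,KM10} obtained results of both kinds for strongly convex integrals. At the boundary they require enough H\"older or fractional Sobolev regularity of the coefficients. As recalled in \cite{OSS}, the existence of regular boundary points remained open for small H\"older exponents and for quasiconvex integrals.

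For quasiconvex integrals with power growth and H\"older coefficients, the interior singular set has dimension less than $n$. This was proved in \cite{KM07} for Lipschitz minimizers, and recently without that restriction by De Filippis, Kristensen, Mingione and Strong \cite{DKMS}. In the other direction, Guerra and Tione \cite{GT} constructed a minimizer of a smooth strongly polyconvex integral in the plane with one singular point. We know of no earlier example of this kind with a singular set of dimension greater than $n-2$.

\emph{The results of this paper.} We keep the hypotheses of \cite{OSS} and replace \eqref{old} by a weaker condition, which allows the averages of $Du$ to diverge (Theorem~\ref{thm1}). The gain matters for the following reason. On a small ball around a singular point, the excess is now comparable to the whole energy, unless $u$ itself oscillates strongly. For convex integrands, freezing the coefficients then shows that the energy in the $r$-neighbourhood of such points decays almost like $r^2$. This gives a dimension bound that does not depend on any modulus of continuity of the coefficients. In particular almost every boundary point is regular, for VMO coefficients and $C^1$ data (Theorem~\ref{thm2}). For H\"older data, $Du$ is H\"older continuous near almost every boundary point, however small the exponent.

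For quasiconvex integrands the answer is negative: every boundary point can be singular, even for smooth autonomous integrands and smooth data (Theorem~\ref{thm3}). The same construction gives Lipschitz minimizers that are singular along an interior hypersurface. Hence the bounds of \cite{KM07,DKMS} cannot in general be brought below $n-1$.

Several ideas are borrowed. Excess functionals normalized by the size of the gradient come from \cite{FM} and are also used in \cite{GSS,OSS}. The Caccioppoli inequality and the blow-up argument follow \cite{Ev}. Estimating a dimension by iterating a covering is familiar from geometric problems \cite{Si}. In the counterexample, as in \cite{GT}, the integrand has a well containing the range of $Du$, and is built from a squared distance by means of null Lagrangians that depend on a base point. That a sum of Jacobians can stay positive up to a line on which the map vanishes goes back to Iwaniec, Verchota and Vogel \cite{IVV}. The new ingredients are a map generated by a hyperbolic toral automorphism, and the proof that the cone over its gradients is polyconvex.

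\emph{Plan of the paper.} Section~\ref{sec:pre} collects known tools. Section~\ref{sec:cac} contains the comparison and Caccioppoli inequalities. Theorems~\ref{thm1} and~\ref{thm2} are proved in Section~\ref{sec:reg}, first for a flat boundary. Theorem~\ref{thm3} is proved in Section~\ref{sec:ex}.

\subsection{Assumptions and statement of the main results}\label{sec:ass}

Let $\varphi\in C^1([0,\infty))\cap C^2((0,\infty))$ be an $N$-function, normalized by $\varphi(1)=1$, such that for some $1<\mu_1\le\mu_2$
\begin{equation}\label{phi}
(\mu_1-1)\varphi'(t)\le t\varphi''(t)\le(\mu_2-1)\varphi'(t)\qquad(t>0).
\end{equation}
We put $p=\min\{\mu_1,2\}$ and $q=\max\{\mu_2,2\}$. The integrand $f(x,u,P)$ is Borel, and of class $C^2$ in $P\in\R^{N\times n}$. The symbols $Df$, $D^2f$ denote derivatives in $P$. We fix $0<\nu\le L$ and nondecreasing concave functions $\omega,\omega_1:[0,\infty)\to[0,1]$ tending to $0$ at $0$. For all values of the variables we assume:
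\begin{itemize}
\item[(F1)] $\nu\varphi(|P|)-L\le f(x,u,P)\le L\varphi(1+|P|)$.
\item[(F2)] $|Df(x,u,P)|\le L\varphi'(1+|P|)$ and $|D^2f(x,u,P)|\le L\varphi''(1+|P|)$.
\item[(F3)] For all $\phi\in C_c^\infty(\R^n;\R^N)$,
\[
\int\big[f(x,u,P+D\phi(y))-f(x,u,P)\big]dy\ge\nu\int\varphi''(1+|P|+|D\phi|)|D\phi|^2dy.
\]
\item[(F4)] There is a nondecreasing function $\cV$ with $\cV(0+)=0$ such that, for $x_0\in\overline\Omega$ and $r\le1$,
\[
|f(x,u,P)-(f(\cdot,u,P))_{\Omega_r(x_0)}|\le\chi_{x_0,r}(x)\varphi(1+|P|)\quad\text{on }\Omega_r(x_0),
\]
where $0\le\chi_{x_0,r}\le2L$ and $\fint_{\Omega_r(x_0)}\chi_{x_0,r}\le\cV(r)$.
\item[(F5)] $|f(x,u,P)-f(x,u_0,P)|\le L\omega(|u-u_0|)\varphi(1+|P|)$.
\item[(F6)] If $|P|\le\frac12(1+|Q|)$, then
\[
|D^2f(x,u,Q+P)-D^2f(x,u,Q)|\le L\varphi''(1+|Q|)\,\omega_1\Big(\frac{|P|}{1+|Q|}\Big).
\]
\end{itemize}
These are the hypotheses of \cite{OSS}, except that (F1) is stated there with $f(x,u,0)$ in place of $-L$. That version implies ours, since (F4) and (F5) make $f(\cdot,\cdot,0)$ bounded. In Theorem~\ref{thm2} we also assume strong convexity:
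\begin{itemize}
\item[(F7)] $D^2f(x,u,P)[Z,Z]\ge\nu\varphi''(1+|P|)|Z|^2$ for all $Z\in\R^{N\times n}$.
\end{itemize}

For $U\subset\Omega$ of positive measure set
\[
M(U)=1+\fint_U|Du|\,dx,\qquad \Phi(U)=\frac1{M(U)}\fint_U|Du-(Du)_U|\,dx .
\]
We write $M(x,r)$ and $\Phi(x,r)$ when $U=\Omega_r(x)$. The \emph{singular set} is
\[
\Sigma_u=\Big\{x\in\overline\Omega:\ \limsup_{r\to0}\Phi(x,r)>0\Big\},
\]
and the other points of $\overline\Omega$ are called \emph{regular}.

\begin{theorem}\label{thm1}
Let $\Omega$ be a bounded $C^1$ domain and $g\in C^1(\overline\Omega;\R^N)$. Let $u$ minimize \eqref{F} in $g+W_0^{1,\varphi}(\Omega;\R^N)$, under \eqref{phi} and {\rm(F1)--(F6)}.
\begin{itemize}
\item[(i)] A point $x\in\overline\Omega$ is regular if and only if
\begin{equation}\label{crit}
\liminf_{r\to0}\big[\Phi(x,r)+\omega(rM(x,r))\big]=0.
\end{equation}
\item[(ii)] $\Sigma_u$ is closed and $Du\in L^t_{\rm loc}(\overline\Omega\setminus\Sigma_u)$ for every $t<\infty$. In particular $u\in C^{0,\alpha}_{\rm loc}(\overline\Omega\setminus\Sigma_u)$ for every $\alpha<1$.
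\item[(iii)] If $\partial\Omega$ and $g$ are of class $C^{1,\alpha}$ and $\cV(t)+\omega(t)\le Lt^\alpha$ for some $\alpha\in(0,1)$, then $Du$ is locally H\"older continuous on $\overline\Omega\setminus\Sigma_u$.
\end{itemize}
\end{theorem}

If \eqref{old} holds, then $\Phi\to0$ and $M$ stays bounded along a sequence of radii. So Theorem~\ref{thm1} contains \cite[Theorem~1.1]{OSS}.

\begin{theorem}\label{thm2}
Under the assumptions of Theorem~\ref{thm1} and {\rm(F7)},
\[
\dim_{\mathcal H}\Sigma_u\le n-\min\{\mu_1,2\}<n-1 .
\]
In particular, $\mathcal H^{n-1}$-almost every point of $\partial\Omega$ is regular. If $f$ does not depend on $u$, then $\dim_{\mathcal H}\Sigma_u\le n-2$.
\end{theorem}

The uniformity in $Q$ of (F6) is essential to our proof. Unlike \cite{Mi,DKM,KM10}, we obtain no fractional differentiability of $Du$.

\begin{theorem}\label{thm3}
Let $n\ge2$, let $\Omega\subset\R^n$ be a bounded smooth domain, and let $\frac12<\gamma\le1$. Let $S$ be either empty or the boundary of a smooth domain compactly contained in $\Omega$. There are $N\in\mathbb N$, a polynomial map $g:\R^n\to\R^N$ of degree two, and $f\in C^\infty(\R^{N\times n})$ with the following properties.
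\begin{itemize}
\item[(i)] $f-\frac12|\cdot|^2$ is polyconvex, $f(0)=0$, $f(P)\ge|P|^2$, and $|D^jf(P)|\le C_j(1+|P|)^{2-j}$ for all $j\ge0$. In particular {\rm(F1)--(F6)} hold with $\varphi(t)=t^2$.
\item[(ii)] The integral $\int_\Omega f(Du)\,dx$ has a unique minimizer $u$ in $g+W^{1,2}_0(\Omega;\R^N)$. It belongs to $C^{0,\gamma}(\overline\Omega)\cap C^\infty(\Omega\setminus S)$, and
\[
\Sigma_u=\partial\Omega\cup S .
\]
\item[(iii)] If $\gamma<\alpha<1$, then $u$ is not $C^{0,\alpha}$ in any relative neighbourhood of any point of $\partial\Omega\cup S$.
\end{itemize}
\end{theorem}

The dimension $N$ comes from a compactness argument and is not explicit.

\section{Preliminaries and basic results}\label{sec:pre}

\subsection{Notation}
We write $(h)_U=\fint_Uh$. In Sections~\ref{sec:pre}--\ref{sec:reg}, unless stated otherwise, constants $c$ depend only on $n,N,\mu_1,\mu_2,\nu,L,\omega_1$. The relation $a\sim b$ means $c^{-1}a\le b\le ca$.

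\subsection{Facts on $N$-functions}
We use the following standard facts; see \cite{DE} and \cite[Section~2.2]{OSS}. The shifted function $\varphi_a$, $a\ge0$, is defined by $\varphi_a(0)=0$ and $\varphi_a'(t)=\varphi'(a+t)t/(a+t)$. It is convex, and $p\le t\varphi_a'(t)/\varphi_a(t)\le q$. Moreover
\begin{equation}\label{shift}
\varphi_a(t)\sim\varphi''(a+t)t^2\sim\frac{\varphi(a+t)}{(a+t)^2}t^2,\qquad \varphi(a+t)\sim\varphi(a)+\varphi_a(t),
\end{equation}
\begin{equation}\label{segment}
\int_0^1\varphi''(1+|Q+tP|)\,dt\sim\int_0^1(1-t)\varphi''(1+|Q+tP|)\,dt\sim\varphi''(1+|Q|+|P|).
\end{equation}
The map $V(P)=\big(\varphi'(1+|P|)/(1+|P|)\big)^{1/2}P$ is a $C^1$ diffeomorphism of $\R^{N\times n}$, and
\begin{equation}\label{V}
|V(P)-V(Q)|^2\sim\varphi_{1+|Q|}(|P-Q|),\qquad |DV(P)Z|^2\sim\varphi''(1+|P|)|Z|^2 .
\end{equation}

Let $\mathcal G$ be the class of integrands $G=G(P)$ satisfying (F1)--(F3) and (F6). For $G\in\mathcal G$ put $G_Q(P)=G(Q+P)-G(Q)-DG(Q)P$. By \eqref{shift}, \eqref{segment} and density,
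\begin{equation}\label{GQ}
|G_Q(P)|+|P||DG_Q(P)|\le c\varphi_{1+|Q|}(|P|),\qquad
\int\varphi_{1+|Q|}(|D\phi|)\le c\int G_Q(D\phi)
\end{equation}
for all $\phi\in W^{1,\varphi}_0$.

\subsection{Auxiliary lemmas}

\begin{lemma}\label{lem:sub}
If $U'\subset U$ and $|U|\le k|U'|$, then
\[
|M(U')-M(U)|\le2k\Phi(U)M(U),\qquad \Phi(U')\le8k\Phi(U).
\]
\end{lemma}

\begin{proof}
Both $M(U)$ and $M(U')$ differ from $1+|(Du)_U|$ by at most $k\Phi(U)M(U)$. The mean oscillation of $Du$ on $U'$ is at most $2k\Phi(U)M(U)$. If $\Phi(U)\le1/(4k)$, then $M(U')\ge M(U)/2$ and the second claim follows. Otherwise it follows from $\Phi(U')\le2$.
\end{proof}

\begin{lemma}[{\cite[Lemma~6.1]{Gi}}]\label{lem:it}
Let $I\ge0$ be bounded on $[a,b]$. Suppose that $I(\sigma)\le\theta I(\tau)+A(\tau-\sigma)^{-k}+B$ for $a\le\sigma<\tau\le b$, where $0\le\theta<1$, $k>0$ and $A,B\ge0$. Then $I(a)\le c(\theta,k)[A(b-a)^{-k}+B]$.
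\end{lemma}

\begin{lemma}[Gurov--Reshetnyak, see \cite{KLS}]\label{lem:GR}
For every $t<\infty$ there is $\eps(n,t)>0$ with the following property. If $h\ge0$ is integrable on a cube $C_0$ and $\fint_C|h-(h)_C|\le\eps(n,t)(h)_C$ for all parallel subcubes $C$, then $h\in L^t(C_0)$.
\end{lemma}

\begin{lemma}[{\cite[Chapter~10]{Gi}, \cite[Section~2.5]{OSS}}]\label{lem:lin}
Let $\cA$ be a constant bilinear form satisfying the strong Legendre--Hadamard condition. Let $U_r$ be $B_r$ or $B_r\cap\{x_n>0\}$. Suppose that $w\in W^{1,p}(U_r)$ solves $\dv(\cA Dw)=0$, with $w=0$ on $\{x_n=0\}$ in the second case. Then $w$ is smooth on $\overline{U_{r/2}}$ and $\sup_{U_{r/2}}r|D^2w|\le c\fint_{U_r}|Dw|$. Here $c$ depends only on $n$, $N$ and the ellipticity bounds.
\end{lemma}

\section{Higher integrability and a Caccioppoli type inequality}\label{sec:cac}

Until Section~\ref{sec:flat} we work in the following model situation. The set $O$ is a ball of radius at most $1$, either centred on $\{x_n=0\}$ or contained in $\{x_n>0\}$, and $\Omega=O\cap\{x_n>0\}$. The map $u\in W^{1,\varphi}(\Omega)$ vanishes on $O\cap\{x_n=0\}$ and minimizes \eqref{F} for its own boundary values.

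A \emph{pair} is $(x,r)$ with $x_n\ge0$ and $B_r(x)\subset O$. It is \emph{standard} if $x_n\ge r$ or $x_n=0$. In the first case every affine map is called \emph{admissible}; in the second, only those vanishing on $\{x_n=0\}$ are. We assume (F1), and in place of the other hypotheses:
\begin{itemize}
\item[(A)] For every pair $(x_0,r)$ and $u_0\in\R^N$ there are $G\in\mathcal G$ and $\chi:\Omega_r(x_0)\to[0,L]$, with mean value at most $\cV(r)$, such that
\[
|f(x,u,P)-G(P)|\le\big(\chi(x)+L\omega(|u-u_0|)\big)\varphi(1+|P|)\quad\text{for }x\in\Omega_r(x_0).
\]
\end{itemize}
In the \emph{convex case} we require in addition that these $G$ satisfy (F7).

\subsection{Freezing the coefficients}
Fix a standard pair $(x,r)$ and write $\Omega_\rho=\Omega_\rho(x)$, $M=M(x,r)$. Let $G$ be given by (A) with $u_0=(u)_{\Omega_{r/2}}$. Let $v$ minimize $\int_{\Omega_{r/2}}G(Dv)$ in $u+W_0^{1,\varphi}(\Omega_{r/2})$. It exists because quasiconvex integrals satisfying (F1) are weakly lower semicontinuous on $W^{1,\varphi}$ \cite{Fo}.

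There is $s=s(n,N,\mu_1,\mu_2,\nu,L)>1$ such that
\[
\fint_{\Omega_{r/2}}\varphi(1+|Dv|)^s\le c\fint_{\Omega_{r/2}}\varphi(1+|Du|)^s\le c\Big(\fint_{\Omega_r}\varphi(1+|Du|)^{1/q}\Big)^{qs}.
\]
These are the usual global and local consequences of Gehring's lemma. They are proved in \cite[Section~3.1]{OSS} by an argument that needs only the two-sided bound (F1). For lowering the exponent on the right to $1/q$, see also \cite[Remark~6.12]{Gi}. Since $\varphi(t)^{1/q}\le\varphi(M)^{1/q}(1+t/M)$, we obtain
\begin{equation}\label{high}
\fint_{\Omega_{r/2}}\big[\varphi(1+|Du|)^s+\varphi(1+|Dv|)^s\big]\le c\varphi(M)^s.
\end{equation}
With $\beta=\frac13(1-\frac1s)$, define for every pair
\[
H(x,r)=\big[\cV(r)+\omega(rM(x,r))\big]^\beta,\qquad \Phi_*(x,r)=\max\{\Phi(x,r),H(x,r)\}.
\]
By Lemma~\ref{lem:sub} and the concavity of $\omega$, if $\Omega_{r'}(x')\subset\Omega_r(x)$ and $r/k\le r'\le r$, then
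\begin{equation}\label{comp}
H(x',r')\le c(n,k)H(x,r),\qquad\Phi_*(x',r')\le c(n,k)\Phi_*(x,r).
\end{equation}

\begin{lemma}\label{lem:almost}
For every $\phi\in W_0^{1,\varphi}(\Omega_{r/2})$,
\[
\int_{\Omega_{r/2}}G(Du)\le\int_{\Omega_{r/2}}G(Du+D\phi)+cH(x,r)^3\varphi(M)r^n .
\]
\end{lemma}

\begin{proof}
It suffices to take $u+\phi=v$. The minimality of $u$ and (A) give
\[
\fint_{\Omega_{r/2}}[G(Du)-G(Dv)]\le\sum_{w=u,v}\fint_{\Omega_{r/2}}\big(\chi+L\omega(|w-u_0|)\big)\varphi(1+|Dw|).
\]
By \eqref{high} and Jensen's inequality, $\fint|Dw|\le cM$ for $w=u,v$. Poincar\'e's inequality for $u-u_0$ and for $v-u$ then gives $\fint|w-u_0|\le crM$. Now apply H\"older's inequality and \eqref{high}, using that $\chi$ and $\omega$ are bounded and $\omega$ is concave.
\end{proof}

\subsection{The Caccioppoli inequality}

\begin{lemma}\label{lem:cac}
Let $\ell$ be admissible, $Q=D\ell$ and $0<\sigma<\tau\le r/2$. Then
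\[
\int_{\Omega_\sigma}\varphi_{1+|Q|}(|Du-Q|)\le c\int_{\Omega_\tau}\varphi_{1+|Q|}\Big(\frac{|u-\ell|}{\tau-\sigma}\Big)+cH(x,r)^3\varphi(M)r^n .
\]
\end{lemma}

\begin{proof}
Put $z=u-\ell$, $\psi=\varphi_{1+|Q|}$ and $E=H(x,r)^3\varphi(M)r^n$. For $\sigma\le\sigma'<\tau'\le\tau$, take a cut-off function $\zeta$ between $B_{\sigma'}(x)$ and $B_{\tau'}(x)$. Then $\zeta z\in W_0^{1,\varphi}(\Omega_{\tau'})$. Lemma~\ref{lem:almost} with $\phi=-\zeta z$ gives
\[
\int_{\Omega_{\tau'}}G_Q(D(\zeta z))\le\int_{\Omega_{\tau'}}\big[G_Q(D(\zeta z))-G_Q(Dz)+G_Q(D((1-\zeta)z))\big]+cE.
\]
The integrand on the right vanishes on $\Omega_{\sigma'}$. By \eqref{GQ},
\[
\int_{\Omega_{\sigma'}}\psi(|Dz|)\le c\int_{\Omega_{\tau'}\setminus\Omega_{\sigma'}}\psi(|Dz|)+c\Big(\frac{\tau-\sigma}{\tau'-\sigma'}\Big)^q\int_{\Omega_\tau}\psi\Big(\frac{|z|}{\tau-\sigma}\Big)+cE .
\]
Add $c$ times the left side to both sides and apply Lemma~\ref{lem:it}.
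\end{proof}

\section{Boundary partial regularity}\label{sec:reg}

\subsection{Decay of the normalized excess}

\begin{lemma}\label{lem:decay}
There are $\vartheta\in(0,\frac1{16}]$ and $\eps_0\in(0,1)$ such that every standard pair with $\Phi_*(x,r)\le\eps_0$ satisfies
\[
\Phi(x,\vartheta r)\le\tfrac12\Phi_*(x,r),\qquad M(x,\vartheta r)\le2M(x,r).
\]
\end{lemma}

\begin{proof}
The second inequality follows from Lemma~\ref{lem:sub} once $\vartheta$ is fixed. We specify $\vartheta$ at the end. Suppose that the first inequality fails for a sequence of minimizers $u_k$, with the same structural constants, and standard pairs $(x_k,r_k)$ with $\lambda_k=\Phi_*(x_k,r_k)\to0$. Then $\lambda_k>0$. We may assume that all pairs are of the same type. Accordingly, let $U_\rho$ be the ball or the upper half ball of radius $\rho$ centred at $0$. Put $M_k=M(x_k,r_k)$.

\smallskip\noindent\textbf{Step 1: Rescaling.}
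There are admissible maps $\ell_k$, with gradients $Q_k$, such that
\[
\fint_{\Omega_{r_k}(x_k)}\big(r_k^{-1}|u_k-\ell_k|+|Du_k-Q_k|\big)\le c\lambda_kM_k.
\]
Indeed, by Poincar\'e's inequality this holds for the affine map $\ell$ with the same mean and mean gradient as $u_k$. In the boundary case, the trace inequality bounds the mean of $|\ell|$ on the flat part by $cr_k\lambda_kM_k$, so we may replace $\ell$ by $x_nD_n\ell$.

Thus $m_k=1+|Q_k|$ satisfies $m_k/M_k\to1$. Let $G^k$ be the frozen integrand, and set
\[
w_k(y)=\frac{(u_k-\ell_k)(x_k+r_ky)}{r_km_k\lambda_k},\quad
\psi_k(t)=\frac{\varphi_{m_k}(m_k\lambda_kt)}{\lambda_k^2\varphi(m_k)},\quad
F_k(P)=\frac{G^k_{Q_k}(m_k\lambda_kP)}{\lambda_k^2\varphi(m_k)} .
\]
Then $\|w_k\|_{W^{1,1}(U_1)}\le c$. By \eqref{shift}, $\psi_k(t)\sim t^2$ for $t\le1/\lambda_k$, and $c^{-1}t^p\le\psi_k(t)\le ct^q$ for $t\ge1$. For a fixed admissible $\ell$ and large $k$ we have $1+|Q_k+m_k\lambda_kD\ell|\sim m_k$. So Lemma~\ref{lem:cac} gives
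\begin{equation}\label{cack}
\int_{U_\sigma}\psi_k(|Dw_k-D\ell|)\le c\int_{U_\tau}\psi_k\Big(\frac{|w_k-\ell|}{\tau-\sigma}\Big)+c\lambda_k\qquad(0<\sigma<\tau\le\tfrac12).
\end{equation}

\smallskip\noindent\textbf{Step 2: A uniform energy bound.}
For $\frac14\le\tau\le\frac12$ let $I(\tau)=\int_{U_\tau}\psi_k(|Dw_k|)$. Since $\psi_k'(a)b\le c\psi_k(a)+c\psi_k(b)$, Sobolev's inequality yields
\[
\|\psi_k(|w_k|)\|_{L^{n/(n-1)}(U_\tau)}\le c\int_{U_\tau}\psi_k(|w_k|)+cI(\tau).
\]
The set $\{|w_k|>T\}$ has measure at most $c/T$. We apply H\"older's inequality on it and absorb a term, to find for all $T\ge c$
\[
\int_{U_\tau}\psi_k(|w_k|)\le cT^q+cT^{-1/n}I(\tau).
\]
Insert this in \eqref{cack} with $\ell=0$, taking for $T$ a large multiple of $(\tau-\sigma)^{-nq}$. This gives $I(\sigma)\le\frac12I(\tau)+c(\tau-\sigma)^{-q-nq^2}$. By Lemma~\ref{lem:it} and the two preceding displays,
\begin{equation}\label{unif}
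\int_{U_{1/4}}\psi_k(|Dw_k|)+\|\psi_k(|w_k|)\|_{L^{n/(n-1)}(U_{1/4})}\le c.
\end{equation}
Along a subsequence, $w_k\to w$ weakly in $W^{1,p}(U_{1/4})$ and almost everywhere. In the boundary case $w$ vanishes on the flat part.

\smallskip\noindent\textbf{Step 3: The limit is $\cA$-harmonic.}
We have $D^2F_k(P)=m_k^2\varphi(m_k)^{-1}D^2G^k(Q_k+m_k\lambda_kP)$. By (F2) and (F6), a subsequence of $F_k$ converges locally uniformly to a quadratic form $\frac12\cA[P,P]$ with $|\cA|\le c$. By (F3), $\cA$ satisfies the Legendre--Hadamard condition with constant $1/c$. For $\phi\in C_c^\infty(U_{1/4})$, Lemma~\ref{lem:almost} gives
\[
\int_{U_{1/4}}[F_k(Dw_k+D\phi)-F_k(Dw_k)]\ge-c\lambda_k .
\]
Let $T\ge1$. On $\{|Dw_k|\le T\}$, the integrand differs from $\cA[Dw_k,D\phi]+\frac12\cA[D\phi,D\phi]$ by a quantity tending uniformly to zero. On $\{|Dw_k|>T\}$ it is at most $c_\phi\psi_k(|Dw_k|)/T$ in modulus, by \eqref{GQ}. The integral of $|Dw_k|$ over the latter set is at most $cT^{1-p}$. Letting $k\to\infty$ and then $T\to\infty$, we get
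\[
\int\cA[Dw,D\phi]+\tfrac12\cA[D\phi,D\phi]\ge0.
\]
Replacing $\phi$ by $t\phi$ with $t\to0^\pm$ shows that $\dv(\cA Dw)=0$.

\smallskip\noindent\textbf{Step 4: Conclusion.}
The first order Taylor polynomial $\ell$ of $w$ at $0$ is admissible. By Lemma~\ref{lem:lin}, $|w-\ell|\le c\vartheta^2$ on $U_{2\vartheta}$. The functions $\psi_k(|w_k-\ell|/\vartheta)$ are equi-integrable by \eqref{unif}. So \eqref{cack} gives
\[
\limsup_{k\to\infty}\fint_{U_\vartheta}\psi_k(|Dw_k-D\ell|)\le c\fint_{U_{2\vartheta}}\frac{|w-\ell|^2}{\vartheta^2}\le c\vartheta^2 .
\]
By Jensen's inequality, $\fint_{U_\vartheta}|Dw_k-D\ell|\le c\vartheta$ for large $k$. Also $M(x_k,\vartheta r_k)/m_k\to1$ by Lemma~\ref{lem:sub}. Hence $\Phi(x_k,\vartheta r_k)\le c_*\vartheta\lambda_k$ for large $k$, with $c_*$ independent of $\vartheta$ and of the sequence. This is a contradiction for $\vartheta=\min\{\frac1{16},\frac1{2c_*}\}$.
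\end{proof}

By the \emph{H\"older case} we mean that $\cV(t)=Lt^\alpha$ and $\omega(t)=\min\{1,Lt^\alpha\}$ for some $\alpha\in(0,1)$.

\begin{lemma}\label{lem:prop}
There is $\eps_1>0$ such that, for every pair with $\Phi_*(x,r)\le\eps_1$,
\[
\Phi_*(x,\rho)\le c(\rho/r)^b\,\Phi_*(x,r)\quad(0<\rho\le r),\qquad\lim_{\rho\to0}\Phi_*(x,\rho)=0.
\]
Here $b=0$ in general, and $b\in(0,1)$, depending also on $\alpha$, in the H\"older case.
\end{lemma}

\begin{proof}
First let $(x,r)$ be standard with $\Phi_*(x,r)\le\eps_0$. Lemma~\ref{lem:decay} gives $\vartheta rM(x,\vartheta r)\le2\vartheta\, rM(x,r)$. So $H(x,\vartheta r)\le H(x,r)$, with an extra factor $(2\vartheta)^{\alpha\beta}$ in the H\"older case. Thus $\Phi_*(x,\vartheta r)\le\vartheta^b\Phi_*(x,r)$, and we can iterate. Moreover $H(x,\vartheta^kr)\to0$ and
\[
\Phi(x,\vartheta^{k+1}r)\le\tfrac12\max\{\Phi(x,\vartheta^kr),H(x,\vartheta^kr)\},
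\]
so $\Phi(x,\vartheta^kr)\to0$. Intermediate radii are handled by \eqref{comp}.

For a general pair with $x_n\ge r/4$, use \eqref{comp} and the standard pair $(x,r/4)$. If $x_n<r/4$, let $\hat x$ be the projection of $x$ onto $\{x_n=0\}$, and apply the first part to $(\hat x,r/2)$. Since $\Omega_\rho(x)\subset\Omega_{2\rho}(\hat x)$ for $x_n\le\rho\le r/4$, the estimate follows for $\rho\ge x_n$. If $x_n>0$, apply the first part once more to $(x,x_n)$. All these applications are allowed if $\eps_1$ is small enough.
\end{proof}

Let $\Sigma$ be the set of $x\in O\cap\{x_n\ge0\}$ at which $\Phi(x,r)$ does not tend to $0$.

\begin{proposition}\label{prop:flat1}
In the model situation, $x\notin\Sigma$ if and only if \eqref{crit} holds. The set $\Sigma$ is closed in $O$. Near each $x\notin\Sigma$, the gradient $Du$ belongs to $L^t$ for any given $t<\infty$, and it is H\"older continuous in the H\"older case.
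\end{proposition}

\begin{proof}
By Lemma~\ref{lem:prop}, \eqref{crit} implies $x\notin\Sigma$. Conversely, if $x\notin\Sigma$, Lemma~\ref{lem:sub} gives $M(x,r/2)\le\frac32M(x,r)$ for small $r$. Hence $rM(x,r)\to0$ and $\Phi_*(x,r)\to0$.

For such $x$ and small $r$, \eqref{comp} and Lemma~\ref{lem:prop} apply to all pairs $(x',r/2)$ with $|x'-x|<r/2$. So these $x'$ are not in $\Sigma$, and
\[
\Phi(x',\rho)\le c(\rho/r)^b\Phi_*(x,r)\qquad(\rho\le r/2).
\]
The right side is as small as we wish if $r$ is small. Lemmas~\ref{lem:sub} and~\ref{lem:GR}, with $h=1+|Du|$, give $Du\in L^t$ near $x$. In the H\"older case, Lemma~\ref{lem:sub} gives $M(x',\rho/2)\le(1+c(\rho/r)^b)M(x',\rho)$. So $M(x',\rho)$ is uniformly bounded, and Campanato's criterion applies.
\end{proof}

\subsection{The size of the singular set}
In this subsection we are in the convex case. Put $\cE(U)=\int_U\varphi(1+|Du|)$.

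\begin{lemma}\label{lem:W}
For every pair $(x,24r)$ there is $W\in W^{1,2}(\Omega_r(x))$ such that
\[
\int_{\Omega_r(x)}|V(Du)-W|^2\le cH(x,24r)^3\cE(\Omega_{24r}(x)),\qquad r^2\int_{\Omega_r(x)}|DW|^2\le c\,\cE(\Omega_{24r}(x)).
\]
\end{lemma}

\begin{proof}
Let $(x',R)=(x,4r)$ if $x_n\ge4r$, and $(x',R)=(\hat x,20r)$ otherwise. This pair is standard, $\Omega_r(x)\subset\Omega_{R/4}(x')$, and $\Omega_R(x')\subset\Omega_{24r}(x)$. Let $G,v,M$ be as in Section~\ref{sec:cac} for this pair. Put $U=\Omega_{R/2}(x')$ and $W=V(Dv)$. By Jensen's inequality, $\varphi(M)R^n\le c\,\cE(\Omega_{24r}(x))$.

The equation $\dv DG(Dv)=0$, together with (F7), \eqref{segment} and \eqref{V}, gives
\begin{equation}\label{strong}
\int_U|V(Dw)-W|^2\le c\int_U[G(Dw)-G(Dv)]\qquad\text{for }w\in v+W_0^{1,\varphi}(U).
\end{equation}
Taking $w=u$ and using Lemma~\ref{lem:almost} and \eqref{comp} proves the first estimate.

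Let $j<n$, and let $\zeta$ be a cut-off function between $B_{R/4}(x')$ and $B_{R/2}(x')$. For small $h$, the map $\Psi_h(y)=y+h\zeta(y)e_j$ is a diffeomorphism of $U$, and $w=v\circ\Psi_h$ is allowed in \eqref{strong}. Changing variables,
\[
\int_UG(Dw)=\int_UG\big(Dv\,(D\Psi_h\circ\Psi_h^{-1})\big)\det D\Psi_h^{-1}.
\]
We have $|G(P)|+|DG(P)||P|+|D^2G(P)||P|^2\le c\varphi(1+|P|)$. So, by \eqref{high}, this is a $C^2$ function of $h$ whose second derivative is at most $c\varphi(M)R^{n-2}$. It is minimal at $h=0$. On $\Omega_{R/4}(x')$ the map $\Psi_h$ is a translation, so \eqref{strong} bounds the difference quotients of $W$:
\begin{equation}\label{tang}
\int_{\Omega_{R/4}(x')}|D_jW|^2\le c\varphi(M)R^{n-2}\qquad(j<n).
\end{equation}

It remains to treat $D_nW$; we work in $\Omega_{R/4}(x')$. Both $\varphi''(1+|Dv|)$ and its reciprocal are at most $c\varphi(1+|Dv|)$, which is integrable. Hence \eqref{V} and \eqref{tang} show that $Dv$ and $DG(Dv)$ have derivatives in $L^1$ in the directions $j<n$. Let $P_1,\dots,P_n$ be the columns of $P$, and put
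\[
Z(P)=(P_1,\dots,P_{n-1},\partial_{P_n}G(P)).
\]
The identity $D_nD_jv=D_jD_nv$ and the equation show that $Z(Dv)\in W^{1,1}$. The map $Z$ is a $C^1$ diffeomorphism, because $G$ is superlinear with positive definite Hessian. So $Dv$ is absolutely continuous on almost every coordinate line, and the equation can be differentiated pointwise almost everywhere. By (F2) and (F7) it gives $|D_nD_nv|\le c\sum_{j<n}|D_jDv|$. By \eqref{V}, $|D_nW|\le c\sum_{j<n}|D_jW|$, which completes the proof.
\end{proof}

\begin{proposition}\label{prop:flat2}
In the convex case $\dim_{\mathcal H}\Sigma\le n-p$. If $\omega\equiv0$, then $\dim_{\mathcal H}\Sigma\le n-2$.
\end{proposition}

\begin{proof}
Fix $\delta\in(0,1)$. Let $\tau\in(0,\frac14]$ be chosen below, and put $\kappa=\min\{\eps_1,\tau^{2/3}\}$. For $\rho_0>0$ let
\[
A=\{x\in\Sigma:\ B_{\rho_0}(x)\subset O,\ H(x,\rho)\le\kappa\text{ for all }\rho\le\rho_0\},\qquad A^\rho=\bigcup_{x\in A}\Omega_\rho(x).
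\]

\smallskip\noindent\textbf{Step 1: On $A$ the excess controls the energy.}
We claim that
\begin{equation}\label{key}
\cE(\Omega_\rho(x))\le c\int_{\Omega_\rho(x)}|V(Du)-Z|^2\qquad\text{for }x\in A,\ \rho\le\rho_0,\ Z\in\R^{N\times n}.
\end{equation}
By Lemma~\ref{lem:prop}, $\Phi(x,\rho)>\eps_1$. Write $Z=V(Q)$ and $e=\fint_{\Omega_\rho(x)}|Du-Q|$. Then $e\ge\frac12\eps_1M(x,\rho)$, so $1+|Q|\le M(x,\rho)+e\le ce$. By \eqref{shift} and Jensen's inequality,
\[
\varphi(1+|Q|)\le c\varphi_{1+|Q|}(e)\le c\fint_{\Omega_\rho(x)}\varphi_{1+|Q|}(|Du-Q|).
\]
Since $\varphi(1+|Du|)\le c\varphi(1+|Q|)+c\varphi_{1+|Q|}(|Du-Q|)$, the claim follows from \eqref{V}.

\smallskip\noindent\textbf{Step 2: Decay of the energy near $A$.}
Let $x\in A$ and $24r\le\rho_0$, and take $W$ from Lemma~\ref{lem:W}. Let $\{x_i\}$ be a maximal $\tau r$-separated subset of $A\cap B_{r/2}(x)$. The convex sets $U_i=\Omega_{2\tau r}(x_i)$ lie in $\Omega_r(x)$ and have bounded overlap. They cover $\Omega_{\tau r}(x')$ for every $x'\in A\cap B_{r/2}(x)$. Apply \eqref{key} with $Z=(W)_{U_i}$, and then Poincar\'e's inequality:
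\[
\sum_i\cE(U_i)\le c\int_{\Omega_r(x)}\big(|V(Du)-W|^2+\tau^2r^2|DW|^2\big)\le c\tau^2\cE(\Omega_{24r}(x)).
\]
Summing over $x$ in a maximal $r/2$-separated subset of $A$ gives
\[
\cE(A^{\tau r})\le c\tau^2\cE(A^{24r}),
\]
with $c$ independent of $\tau$. Choose $\tau$ so that $c\tau^2\le(\tau/24)^{2-\delta}$. Iteration gives $|A^\rho|\le\cE(A^\rho)\le C\rho^{2-\delta}$ for $\rho\le\rho_0$, with $C$ independent of $\rho$. Hence $\dim_{\mathcal H}A\le n-2+\delta$.

\smallskip\noindent\textbf{Step 3: The remaining points.}
A point of $\Sigma$ at which $H(x,\rho)\to0$ belongs to one of the sets $A$ with $\rho_0=1/k$, $k\in\mathbb N$. As $\delta$ is arbitrary, such points form a set of dimension at most $n-2$. If $\omega\equiv0$ there are no others. In general, the other points satisfy $\limsup_{\rho\to0}\rho M(x,\rho)>0$, and therefore
\[
\limsup_{\rho\to0}\rho^{p-n}\int_{\Omega_\rho(x)}|Du|^p>0.
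\]
Since $Du\in L^p$, they form a set of dimension at most $n-p$, by the usual density estimate \cite[Chapter~2]{Gi}.
\end{proof}

\subsection{Proof of Theorems~\ref{thm1} and~\ref{thm2}}\label{sec:flat}

The statements are local, so it suffices to reduce to the model situation. Constants may now depend on $\Omega$ and $g$.

First, $f$ satisfies the inequality in (A) on every $\Omega_r(x_0)$, with $4L$ and $2\cV$ in place of $L$ and $\cV$. Indeed, choose $\bar x\in\Omega_r(x_0)$ with $\chi_{x_0,r}(\bar x)\le\cV(r)$, and take $G=f(\bar x,u_0,\cdot)$ and $\chi=\chi_{x_0,r}+\chi_{x_0,r}(\bar x)$. Near interior points, a translation now gives the model situation.

Near a boundary point write $\Omega=\{x_n>h(x')\}$ after a rotation, and let $T(x)=(x',x_n-h(x'))$. This map is $C^1$, bi-Lipschitz and volume preserving. The map $\tilde u=(u-g)\circ T^{-1}$ vanishes on the flat boundary and is a minimizer for
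\[
\tilde f(y,w,P)=f\big(x,w+g(x),P\,DT(x)+Dg(x)\big),\qquad x=T^{-1}(y).
\]
This integrand satisfies (F1) with new constants. Let $\omega_0$ be a concave modulus of continuity of $DT$ and $Dg$. Given a pair $(T(x_0),r)$ and $w_0\in\R^N$, take $G$ as above for $\Omega_{cr}(x_0)$ and $u_0=w_0+g(x_0)$. Put
\[
\tilde G(P)=G\big(P\,DT(x_0)+Dg(x_0)\big).
\]
Since $1+|P\,DT(x_0)+Dg(x_0)|\sim1+|P|$, the integrand $\tilde G$ satisfies (F1), (F2) and (F6), with new constants and a new $\omega_1$ that do not depend on the pair. It satisfies (F3) by a linear change of variables, and (F7) if $f$ does. By (F2), for $y\in B_r(T(x_0))$ with $y_n>0$,
\[
|\tilde f(y,w,P)-\tilde G(P)|\le c\big[\chi(x)+\omega(r)+\omega_0(r)+\omega(|w-w_0|)\big]\varphi(1+|P|).
\]
So (A) holds with $\cV(r)$ replaced by $c[\cV(cr)+\omega(r)+\omega_0(r)]$ and with the same $\omega$. Under the hypotheses of Theorem~\ref{thm1}(iii) we are in the H\"older case, after enlarging the moduli.

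Finally, for small sets $U$ we have $M_u(U)\sim M_{\tilde u}(TU)$ and
\[
\Phi_u(U)+\omega_0(\operatorname{diam}U)\sim\Phi_{\tilde u}(TU)+\omega_0(\operatorname{diam}U).
\]
With Lemma~\ref{lem:sub}, this shows that $T$ preserves both the singular set and condition \eqref{crit}. The theorems now follow from Propositions~\ref{prop:flat1} and~\ref{prop:flat2} and Morrey's embedding. \qed

\section{Minimizers without regular boundary points}\label{sec:ex}

Let $\Omega,S,\gamma$ be as in Theorem~\ref{thm3}. Constants $c,C>0$ may now depend on all objects already fixed. A \emph{null form} is a linear combination of $2\times2$ minors. By a \emph{polyaffine} function we mean the sum of an affine function and a null form. For such a function $\Lambda$, the integral $\int_\Omega\Lambda(Dv)$ depends only on the trace of $v\in W^{1,2}(\Omega)$.

We first define a map whose gradient lies in a cone $K$. We then show that $K$ can be separated from any other matrix by a polyaffine function, and use this to build an integrand with a well on $K$.

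\subsection{The map}
Put $\Omega_0=\Omega\setminus S$. Choose $d_0\in C^\infty(\R^n)$ with $\{d_0=0\}=\partial\Omega\cup S$ and $Dd_0\ne0$ on this set. Let $d=|d_0|$.

The matrix $B_0=\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)$ is an automorphism of $\mathbb T^2=\R^2/\mathbb Z^2$. It has an eigenvector $\mathbf e$ with eigenvalue $\lambda>1$. The quotient $\mathcal T$ of $(\mathbb T^2)^n\times(0,\infty)$ by
\[
(\theta_1,\dots,\theta_n,r)\sim(B_0\theta_1,\dots,B_0\theta_n,\lambda r)
\]
is a closed manifold. The vector fields $E_0=r\partial_r$ and $E_j=r\,\mathbf e\cdot\nabla_{\theta_j}$, $1\le j\le n$, descend to $\mathcal T$ and are linearly independent at each point. Embed $\mathcal T$ in a Euclidean space and extend these fields smoothly. Define $\iota:\Omega_0\to\R^{n+2}\times\mathcal T\subset\R^m$ by
\[
\iota(x)=\big(x,\ d(x)^{1-\gamma},\ \operatorname{sign}d_0(x),\ [x_1\mathbf e,\dots,x_n\mathbf e,d(x)]\big),
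\]
and let $\cM$ be the closure of $\iota(\Omega_0)$. This set is compact.

Denote the first coordinates of $y\in\R^m$ by $x=x(y)\in\R^n$, $s=s(y)$ and $\epsilon=\epsilon(y)$. We regard $d=\epsilon d_0(x)$ and $D_jd=\epsilon D_jd_0(x)$ as smooth functions of $y$. On $\cM$ we have $s=d^{1-\gamma}$, read as $s=1$ if $\gamma=1$. If $y\in\cM$ and $d(y)\neq0$, then $y=\iota(x(y))$.

The smooth vector fields
\[
X_j=d\,\partial_{x_j}+(1-\gamma)s\,D_jd\,\partial_s+E_j+D_jd\,E_0\qquad(1\le j\le n)
\]
on $\R^m$ are linearly independent on $\cM$, and $d\,D_j\iota=X_j\circ\iota$. For functions on $\R^m$ put
\[
Y_j\phi=X_j\phi+\gamma\,D_jd\,\phi,\qquad\{\phi,\psi\}_{jk}=Y_j\phi\,Y_k\psi-Y_k\phi\,Y_j\psi .
\]
We call the latter expression a \emph{bracket}. By construction,
\begin{equation}\label{Y}
D_j(d^\gamma\phi\circ\iota)=d^{\gamma-1}(Y_j\phi)\circ\iota .
\end{equation}

Let $z_k=x_1+ix_k$ for $2\le k\le n$. Let $g_0$ be the map whose components are the real and imaginary parts of all $z_k$ and $z_k^2$. For an integer $\ell$, to be fixed later, let $\phi_1,\phi_2,\dots$ be the monomials on $\R^m$ of degree at most $\ell$. Define
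\[
u_0=\big(g_0,\ d^\gamma\phi_1\circ\iota,\ d^\gamma\phi_2\circ\iota,\ \dots\big):\Omega_0\to\R^N .
\]
Let $A(y)\in\R^{N\times n}$ be the matrix whose rows are those of $s\,Dg_0(x)$, followed by the vectors $(Y_j\phi_i(y))_{j\le n}$. Then
\begin{equation}\label{Du}
Du_0=d^{\gamma-1}A\circ\iota\in K,\qquad\text{where }K=\{tA(y):\ t\ge0,\ y\in\cM\}.
\end{equation}
Increasing $\ell$ only appends rows to $A$. Every bracket of polynomials of degree at most $\ell$ has the form $J(A(y))$ for a null form $J$.

Let $J^g$ be the sum, over $2\le k\le n$, of the two minors formed from the columns $1,k$ and the rows belonging to $z_k$ and to $z_k^2$. For $A(y)$, these $2\times2$ blocks represent multiplication by the complex numbers $s$ and $2sz_k$. Hence, with $\zeta(y)=s(y)(1,x(y))\in\R^{n+1}$,
\begin{equation}\label{Jg}
J^g\Big(\sum_i\beta_iA(y_i)\Big)\ge\Big|\sum_i\beta_i\zeta(y_i)\Big|^2\qquad\text{for all }\beta_i\in\R.
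\end{equation}

\subsection{Positive null forms}
We call $\phi$ \emph{flat at $a$} if $\phi(a)=0$ and $D\phi(a)=0$. Put $w_a(y)=s(y)^2|x(y)-x(a)|^2$.

\begin{lemma}\label{lem:pos}
For every $a\in\cM$ there are $C_a>0$ and a finite sum $h_a$ of brackets of polynomials flat at $a$ such that
\[
h_a(y)+C_aw_a(y)\ge|y-a|^2\qquad\text{in a neighbourhood of }\cM .
\]
\end{lemma}

\begin{proof}
On a large ball, a function $\phi$ flat at $a$ satisfies $|Y_j\phi(y)|\le C\|\phi\|_{C^2}|y-a|$. By approximation in $C^2$ and scaling, it therefore suffices to obtain the lower bound $c|y-a|^2$ using flat $C^2$ functions.

Choose affine coordinates $\xi_1,\dots,\xi_m$ centred at $a$ with $X_j(a)=\partial_{\xi_j}$ for $j\le n$. Put $r=|\xi|$ and $\xi'=(\xi_1,\dots,\xi_n)$. Then
\[
h^0=\{\tfrac12(\xi_1^2-\xi_2^2),\xi_1\xi_2\}_{12}+\sum_{i\ge3}\{\xi_1\xi_i,\xi_2\xi_i\}_{12}=r^2+O(r^3).
\]
We shall find $C_0>0$ and a sum $h$ of brackets of flat $C^2$ functions such that
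\begin{equation}\label{goal}
h=o(r^2)\ \text{ as }y\to a,\qquad h+C_0w_a>0\ \text{ on }\cM\setminus\{a\}.
\end{equation}
For large $k$, the function $h^0+k(h+C_0w_a)$ is then positive on $\cM\setminus\{a\}$ and at least $r^2/2$ near $a$. The lemma follows by compactness.

\smallskip\noindent\textbf{Step 1: Divergences are sums of brackets.}
For $b:\R^m\to\R^n$ let
\[
\cD b=\sum_j\big(X_jb_j+(2\gamma-1)D_jd\,b_j\big),\qquad\text{so that}\quad\dv(d^{2\gamma-1}b\circ\iota)=d^{2\gamma-2}(\cD b)\circ\iota .
\]
By linear independence, there are smooth $c_{ki}$ with $\sum_{i=1}^mc_{ki}X_jy_i=\delta_{jk}$ on $\cM$. Put $y_0=1$ and $c_{k0}=-\sum_{i\ge1}c_{ki}y_i$. Then $\sum_{i\ge0}c_{ki}Y_j(\psi y_i)=\psi\delta_{jk}$ on $\cM$.

Given $\phi,\psi\in C^2$ and $k$, let $v_i=d^\gamma(\phi c_{ki})\circ\iota$ and $v_i'=d^\gamma(\psi y_i)\circ\iota$. By \eqref{Y}, $\sum_iv_iDv_i'=d^{2\gamma-1}((\phi\psi)\circ\iota)\,e_k$. Taking the curl, and passing to the closure, we obtain
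\begin{equation}\label{div}
\sum_{i=0}^m\{\phi c_{ki},\psi y_i\}_{jk}=\cD(\phi\psi e_j)\quad\text{on }\cM,\qquad j\ne k .
\end{equation}

\smallskip\noindent\textbf{Step 2: A field of positive divergence.}
Let $b^0=Dd+\kappa\,d\,(x-x(a))$. On $\cM\cap\{d=0\}$ we have $\cD b^0=(2\gamma-1)|Dd|^2$, which is positive because $\gamma>\frac12$. If $d(a)>0$, the second term of $b^0$ contributes $\kappa nd(a)^2$ at $a$, and we choose $\kappa$ so that $\cD b^0(a)>0$. Thus $\cD b^0>0$ on $\cM\cap\{w_a=0\}$. So $\cD b^0+C_0w_a\ge c$ on $\cM$ for some $C_0$.

Next let $b^1=r^{-3/2}\xi'$. We have $X_j\xi_i=\delta_{ij}+O(r)$ and $X_jr=\xi_j/r+O(r)$. Hence, on $\cM\setminus\{a\}$,
\[
\cD b^1=r^{-3/2}\Big(n-\frac{3|\xi'|^2}{2r^2}+O(r)\Big)\ge\frac14r^{-3/2}-C,\qquad\sum_jb^1_jX_jr\ge-C .
\]
For a small fixed $\eta>0$, the field $b=b^0+\eta b^1$ therefore satisfies
\[
\cD b+C_0w_a\ge\frac\eta4r^{-3/2},\qquad\sum_jb_jX_jr\ge-C\qquad\text{on }\cM\setminus\{a\}.
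\]

\smallskip\noindent\textbf{Step 3: Cutting off at $a$.}
Let $\psi=r^4/(r^2+\eps^2)^2$. Then $0\le\psi\le1$ and
\[
0\le\frac{\partial_r\psi}{\psi}=\frac{4\eps^2}{r(r^2+\eps^2)}\le4\eps^{1/2}r^{-3/2}.
\]
For small $\eps$ it follows that
\[
\cD(\psi^2b)+C_0w_a\ge\psi^2r^{-3/2}\Big(\frac\eta4-C\eps^{1/2}\Big)>0\qquad\text{on }\cM\setminus\{a\}.
\]
The functions $\psi$ and $\psi b_j$ are $C^2$, and they vanish at $a$ together with their first and second derivatives. Apply \eqref{div} with $\phi=\psi b_j$ and sum over $j$. This gives a function $h$ satisfying \eqref{goal}.
\end{proof}

\begin{lemma}\label{lem:null}
There are $\ell_0$, a bounded open set $\cU\supset\cM$, and a finite family of null forms involving only the rows present for $\ell=\ell_0$, with the following property. For each $a\in\cU$, some member $J_a$ of the family satisfies
\begin{equation}\label{J}
J_a\big(tA(y)-\tau A(a)\big)\ge(t-\tau)^2+t^2|y-a|^2\qquad\text{for all }y\in\cU,\ t,\tau\in\R .
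\end{equation}
\end{lemma}

\begin{proof}
Fix $a\in\cM$. Take the null form corresponding to $h_a$. Add $C_a$ times the minors, in the columns $1,k$, of the row combinations corresponding to $(z_k-z_k(x(a)))^2$, for $2\le k\le n$. The resulting form $J'$ satisfies $J'(A(y))\ge h_a(y)+C_aw_a(y)$. It involves only row combinations that vanish on $A(a)$. Hence
\[
J'(tA(y)-\tau A(a))=t^2J'(A(y))\ge t^2|y-a|^2\qquad\text{for $y$ near }\cM.
\]
The form $J''$ corresponding to $\{\xi_1,\xi_2\}_{12}$ has $J''(A(a))=1$. So $J''(tA(y)-\tau A(a))\ge\frac12(t-\tau)^2-Ct^2|y-a|^2$. A positive combination $J$ of $J'$ and $J''$ thus satisfies \eqref{J} with twice the right side, for $y$ in a bounded neighbourhood $\cU_a$ of $\cM$.

The same $J$ works for $a'$ near $a$. Indeed, let $y$ lie in a fixed neighbourhood $\cU_a'\Subset\cU_a$ of $\cM$, and put $y'=y-a'+a\in\cU_a$. Since $A$ is smooth,
\[
\big|[tA(y)-\tau A(a')]-[tA(y')-\tau A(a)]\big|\le C|a'-a|\big(|t-\tau|+|t||y-a'|\big).
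\]
Each of the two matrices in square brackets has norm at most $C(|t-\tau|+|t||y-a'|)$, and $|y'-a|=|y-a'|$. So \eqref{J} holds at $a'$ for all $y\in\cU_a'$, provided $a'$ is in a small ball around $a$. Cover $\cM$ by finitely many such balls. Let $\cU$ be their union, intersected with the corresponding sets $\cU'_a$.
\end{proof}

\subsection{Polyconvexity of the cone}

\begin{lemma}\label{lem:hull}
For all sufficiently large $\ell$ the following holds. Let $\sigma_i,t_i\ge0$ and $y_i\in\cM$ be finite families with $\sum\sigma_i^2=1$, and let $P=\sum\sigma_it_iA(y_i)$. If
\begin{equation}\label{minors}
J(P)=\sum_it_i^2J(A(y_i))\qquad\text{for every null form }J,
\end{equation}
then $P\in K$.
\end{lemma}

\begin{proof}
Expanding the quadratic form shows that \eqref{minors} implies
\begin{equation}\label{var}
\sum_iJ\big(t_iA(y_i)-\sigma_iB\big)=J(P-B)\qquad\text{for every }B\in\R^{N\times n}.
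\end{equation}
Suppose that there are counterexamples along a sequence $\ell\to\infty$. By homogeneity we may assume $\sum t_i^2=1$. Along a subsequence, the measures
\[
\mu_\ell=\sum t_i^2\delta_{y_i},\qquad\mu_\ell'=\sum\sigma_it_i\delta_{y_i}
\]
converge weakly to measures $\mu,\mu'$ on $\cM$, and $\mu(\cM)=1$. By the Cauchy--Schwarz inequality, $\supp\mu'\subset\supp\mu$.

\smallskip\noindent\textbf{Step 1: $\mu=\mu'=\delta_a$ for some $a\in\cM$.}
Define $T(\phi)=\big(\int Y_j\phi\,d\mu'\big)_{j\le n}$. This is an $\R^n$-valued distribution of order at most one. By \eqref{minors},
\begin{equation}\label{wedge}
\int\{\phi,\psi\}_{jk}\,d\mu=T_j(\phi)T_k(\psi)-T_k(\phi)T_j(\psi)
\end{equation}
for all polynomials, and hence for all smooth functions. We claim that, for some $a\in\supp\mu$,
\begin{equation}\label{vanish}
\int\{\phi,\psi\}_{jk}\,d\mu=0\qquad\text{for all smooth $\phi,\psi$ flat at }a .
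\end{equation}
If $T(\phi)\wedge T(\psi)$ always vanishes, any $a\in\supp\mu$ will do. Otherwise, partitions of unity give $\phi,\psi$ with supports of arbitrarily small diameter and $T(\phi)\wedge T(\psi)\ne0$. By \eqref{wedge} these supports meet. If the support of $\chi$ is disjoint from both, then $T(\chi)$ is parallel to both $T(\phi)$ and $T(\psi)$, so it is zero. Hence $T$ is supported at a single point $a\in\supp\mu$. Being of order at most one, it annihilates functions flat at $a$. This proves \eqref{vanish}.

Next, \eqref{var} with $J=J^g$ and $B=P$, together with \eqref{Jg}, gives $t_i\zeta(y_i)=\sigma_i\sum_j\sigma_jt_j\zeta(y_j)$ for every $i$. So the vectors $\zeta(y)$, $y\in\supp\mu_\ell$, are parallel. In the limit,
\begin{equation}\label{par}
s(y)s(y')|x(y)-x(y')|=0\qquad\text{for }y,y'\in\supp\mu .
\end{equation}
Suppose that $w_a(y)>0$ for some $y\in\supp\mu$. Then \eqref{par} forces $s(a)=0$, so $\gamma<1$. In that case a point of $\cM$ with $s>0$ is determined by its coordinate $x$. By \eqref{par}, $y$ is then the only point of $\supp\mu$ with $s>0$, hence an isolated atom. Choosing $\phi,\psi$ supported near $y$ with $\{\phi,\psi\}_{12}(y)=1$ contradicts \eqref{vanish}.

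Thus $w_a=0$ on $\supp\mu$. Now \eqref{vanish} and Lemma~\ref{lem:pos} give $\mu=\delta_a$. So $\mu'=\tau\delta_a$ with $\tau\ge0$, and \eqref{wedge} for $\{\xi_1,\xi_2\}_{12}$ gives $\tau=1$.

\smallskip\noindent\textbf{Step 2: $\mu_\ell'$ is concentrated at one point for large $\ell$.}
Put
\[
\tau_\ell=\mu'_\ell(\cM),\qquad a_\ell=\frac1{\tau_\ell}\int y\,d\mu'_\ell,\qquad v_\ell=\int|y-a_\ell|^2d\mu'_\ell .
\]
By Step 1, $\tau_\ell\to1$, $a_\ell\to a$ and $v_\ell\to0$. In particular $a_\ell\in\cU$ for large $\ell$. By Taylor's formula and the choice of $a_\ell$, the rows of $P-\tau_\ell A(a_\ell)$ that are present for $\ell_0$ have size at most $Cv_\ell$. Here and below $C$ is independent of $\ell$. So \eqref{J} and \eqref{var}, with $B=\tau_\ell A(a_\ell)$, give
\[
\Delta:=\sum_i\big[(t_i-\sigma_i\tau_\ell)^2+t_i^2|y_i-a_\ell|^2\big]\le Cv_\ell^2 .
\]
On the other hand, since $\cU$ is bounded,
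\[
\tau_\ell v_\ell\le\sum_i\big(t_i+|t_i-\sigma_i\tau_\ell|\big)t_i|y_i-a_\ell|^2\le C\Delta .
\]
Thus $v_\ell\le Cv_\ell^2$, and $v_\ell=0$ for large $\ell$. Then $a_\ell\in\cM$ and $P=\tau_\ell A(a_\ell)\in K$, a contradiction.
\end{proof}

We now fix $\ell\ge\ell_0$ as in Lemma~\ref{lem:hull}. This fixes $N$. By \eqref{J} and the smoothness of $A$,
\begin{equation}\label{emb}
|tA(y)-\tau A(a)|^2\sim(t-\tau)^2+t^2|y-a|^2\qquad(y,a\in\cU).
\end{equation}
Hence $K$ is a closed cone, and $\mathcal C=\{tA(y):t>0,\ y\in\cU\}$ is a smooth embedded submanifold containing $K\setminus\{0\}$.

\begin{lemma}\label{lem:sep}
For every $P\notin K$ there is a polyaffine $\Lambda$ with $\Lambda(P)>0$ and $\Lambda(B)\le-1-|B|^2$ for all $B\in K$.
\end{lemma}

\begin{proof}
Let $\mathbf m(B)$ be the vector of $2\times2$ minors of $B$. The convex hull of
\[
\big\{(\sigma^2,\ \sigma tA(y),\ t^2\mathbf m(A(y))):\ \sigma,t\ge0,\ \sigma^2+t^2=1,\ y\in\cM\big\}
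\]
is compact. It does not contain $0$, because $J_a(A(y))\ge1$ by \eqref{J}. By Lemma~\ref{lem:hull} it contains no positive multiple of $(1,P,\mathbf m(P))$. Separating it from the closed ray through this vector gives a polyaffine $\Lambda$ with $\Lambda(P)\ge0$ and $\Lambda(tA(y))\le-c(1+t^2)$. Add $c/2$ and multiply by a large constant.
\end{proof}

\subsection{The integrand}
Step 1 of the next proof is a conical version of the argument in \cite[Section~3]{GT}. Step 3 uses a regularized maximum, as in Richberg's approximation theorem \cite[Chapter~I, \S5]{De}.

\begin{proposition}\label{prop:F}
There are $\nu,T>0$, a polyaffine $\Lambda_0$ and a nonnegative $F\in C^\infty(\R^{N\times n})$ such that:
\begin{itemize}
\item[(a)] $K\cap\{|P|\ge T\}\subset\{F=0\}\subset K$;
\item[(b)] $F-\frac\nu2|\cdot|^2$ is polyconvex;
\item[(c)] $F(2P)=4F(P)$ for $|P|\ge T$;
\item[(d)] $F\ge\Lambda_0+\nu|\cdot|^2$, with equality near $0$.
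\end{itemize}
\end{proposition}

\begin{proof}
Let $U_\delta=\{P:\dist(P,K)<\delta|P|\}$. Let $\mathcal S_\kappa$ be the class of functions of the form $\kappa|\cdot|^2$ plus a polyaffine function.

\smallskip\noindent\textbf{Step 1: The integrand near $K$.}
Choose $\Psi\ge0$ that is positively $2$-homogeneous, smooth away from $0$, and vanishes exactly on $K$. Put $G_0=\dist^2(\cdot,\mathcal C)+\Psi$. This function is smooth on $U_\delta$ for small $\delta$, and its zero set is $K$.

Let $B=\tau A(a)\in K\setminus\{0\}$. Then $DG_0(B)=0$ and $\frac12D^2G_0(B)[Z,Z]\ge|Z^\perp|^2$, where $Z^\perp$ is the component of $Z$ normal to $\mathcal C$. By \eqref{J} and \eqref{emb}, $J_a(B'-B)\ge c|B'-B|^2$ for $B'\in\mathcal C\cup\{0\}$. Letting $B'\to B$ gives $J_a(Z)\ge c|Z|^2$ on the tangent space at $B$. Put $J_B=\eps J_a$. For small $\eps,\nu>0$, independent of $B$, we then have
\begin{equation}\label{two}
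\tfrac12D^2G_0(B)[Z,Z]+J_B(Z)\ge4\nu|Z|^2,\qquad J_B(B'-B)\ge4\nu|B'-B|^2
\end{equation}
for all $Z$ and all $B'\in K$.

For $P\in U_\delta$ with $|P|=1$, choose a nearest point $B\in K$ and define $S_P\in\mathcal S_{2\nu}$ by
\[
S_P(Q)=G_0(P)+DG_0(P)(Q-P)-J_B(Q-P)+2\nu|Q-P|^2 .
\]
We claim that, for small $\delta$, $S_P\le G_0$ on $U_\delta$ and $S_P(0)\le-\nu$. By Taylor's formula and the first inequality in \eqref{two}, there is $r_0\in(0,\frac12)$, independent of $P$ and of small $\delta$, such that $S_P(Q)\le G_0(Q)$ for $|Q-P|\le r_0$. Now let $Q\in U_\delta\cup\{0\}$ with $|Q-P|>r_0$, and let $B'\in K$ be nearest to $Q$. Then
\[
|(Q-P)-(B'-B)|\le\delta(1+|Q|)\le C\delta|Q-P|,\qquad G_0(P)+|DG_0(P)|\le C\delta .
\]
The second inequality in \eqref{two} gives $S_P(Q)\le(C\delta-2\nu)|Q-P|^2$. The claim follows once $C\delta\le\nu$. We fix such a $\delta$.

\smallskip\noindent\textbf{Step 2: A homogeneous extension.}
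By Lemma~\ref{lem:sep} and compactness, there are finitely many $S^i\in\mathcal S_{2\nu}$ with $S^i\le-1-|\cdot|^2$ on $K$ and $\max_iS^i>0$ on $\{|P|=1\}\setminus U_\delta$. All of them are negative on $U=U_{\delta'}$ for some $\delta'<\min\{\delta,1\}$. Define
\[
G(Q)=\sup\big\{t^2S(Q/t):\ t>0,\ \text{$S$ is one of the $S_P$ or $S^i$}\big\}.
\]
These polynomials $S$ have uniformly bounded coefficients and satisfy $S(0)\le-c$. So $G\le C|\cdot|^2$. Thus $G$ is a finite supremum of functions in $\mathcal S_{2\nu}$; in particular it is polyconvex and continuous. It is positively $2$-homogeneous, equal to $G_0$ on $U$, zero on $K$, and positive elsewhere.

\smallskip\noindent\textbf{Step 3: Smoothing.}
Fix $0<\eta<\nu\delta'^2/32$ and put $e(Q)=\eta|Q|^2/4$. Let $Z=\{1\le|P|\le2\}\setminus U$. For $P\in Z$, choose $S\in\mathcal S_{2\nu}$ with $S\le G$ and $S(P)>G(P)-\eta$, and put
\[
R=S+2\eta-\nu|\cdot-P|^2\in\mathcal S_\nu .
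\]
Then $R>G+e$ near $P$, while $R+e<G$ outside $B_{\delta'/2}(P)$. This ball is disjoint from $K$ and lies in $\{\frac12<|Q|<3\}$. Choose finitely many such functions $R_i$, $i\ge1$, with $\max_iR_i>G+e$ on $Z$. For integers $k\ge0$ put $R_{i,k}(Q)=4^kR_i(2^{-k}Q)$. These functions belong to $\mathcal S_\nu$, and
\begin{align*}
&R_{i,k}+e<G&&\text{on $K$, and outside }\{2^{k-1}<|Q|<3\cdot2^k\},\\
&\sup_{i,k}R_{i,k}>G+e&&\text{on }\{|Q|\ge1\}\setminus U .
\end{align*}
Finally take any $S\in\mathcal S_{2\nu}$ with $S\le G$, and put $R_0=S+C-\nu|\cdot|^2\in\mathcal S_\nu$. We choose $C$ so large that $R_0>G+e$ on $\{|Q|\le1\}$. There is $T\ge3$ such that $R_0+e<G$ on $\{|Q|\ge T\}$.

Let $(H_\alpha)$ be the countable family consisting of $G$, $R_0$ and all $R_{i,k}$. Let $\tau_\alpha$ be independent random variables with a common smooth even density supported in $[-\frac12,\frac12]$. Define
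\[
F(Q)=\mathbb E\,\sup_\alpha\big(H_\alpha(Q)+\tau_\alpha e(Q)\big).
\]
Where $H_\alpha+e<H_{\alpha'}$ for some $\alpha'$, the index $\alpha$ can be discarded. So near any point only finitely many indices remain, and $G$ remains only near points of $U$, where it is smooth. For $Q\ne0$, the value $F(Q)/e(Q)$ is a mollification of the maximum function, evaluated at the remaining $H_\alpha(Q)/e(Q)$. Hence $F$ is smooth away from $0$. For $|Q|\le\frac12$ only $R_0$ remains, so $F=R_0$ there.

Since the $\tau_\alpha$ have mean zero, $F\ge G\ge0$ and $F\ge R_0$. This gives (d) with $\Lambda_0=R_0-\nu|\cdot|^2$. On $K\cap\{|Q|\ge T\}$ only $G$ remains, which gives (a). Each function $H_\alpha+\tau_\alpha e-\frac\nu2|\cdot|^2$ is polyconvex, and suprema and averages preserve polyconvexity. This gives (b). For $|Q|\ge T$ both $R_0$ and the $R_{i,0}$ are discarded, and $R_{i,k+1}(2Q)=4R_{i,k}(Q)$. This gives (c).
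\end{proof}

\subsection{Proof of Theorem~\ref{thm3}}
Put $f=(F-\Lambda_0)/\nu$. Part (i) follows from (b), (c) and (d). The integrands $f$ and $F$ have the same minimizers in each Dirichlet class.

By \eqref{Du} and \eqref{emb}, $|Du_0|\sim d^{\gamma-1}$. Choose $\Theta>0$ so that $u=\Theta u_0$ satisfies $|Du|\ge T$ on $\Omega_0$, and let $g=\Theta(g_0,0)$. We have $|u-g|\le Cd^\gamma$ and $|Du|\le Cd^{\gamma-1}$, with $\gamma>\frac12$. So $u$ extends to a map in $C^{0,\gamma}(\overline\Omega)\cap(g+W_0^{1,2}(\Omega))$, which is smooth on $\Omega_0$. By \eqref{Du} and (a), $F(Du)=0$ almost everywhere. Since $F\ge0$, the map $u$ is a minimizer.

If $v$ is another minimizer, then $F(Dv)=0$ almost everywhere. So for almost every $x$ we have $Dv(x)=tA(y)$, with $t\ge0$ and $y\in\cM$. By \eqref{Jg},
\[
J^g(Dv(x)-Du(x))\ge|t\zeta(y)-\Theta(1,x)|^2 .
\]
The left side has integral zero, since $v-u\in W_0^{1,2}$. Hence $ts(y)=\Theta$ and $x(y)=x$ for almost every $x$. This means $y=\iota(x)$ and $t=\Theta d(x)^{\gamma-1}$. So $v=u$.

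Let $\gamma<1$. The component of $u$ belonging to the monomial $1$ is $\Theta d^\gamma$. It is not $C^{0,\alpha}$, for any $\alpha>\gamma$, near any point of $\partial\Omega\cup S$. This proves (iii). By Theorem~\ref{thm1}(ii), it also proves that $\Sigma_u=\partial\Omega\cup S$.

Let $\gamma=1$. Then $Du=\Theta A\circ\iota$ is bounded and $d^2|D^3u|\le C$. By \eqref{emb}, $d\,|D_1Du|=\Theta|X_1A|\circ\iota\ge c$. Given $x_0\in\partial\Omega\cup S$ and a small $r$, choose $x'\in\Omega_{r/2}(x_0)$ with $d(x')\sim r$. By Taylor's formula, the mean oscillation of $Du$ on $B_{\kappa r}(x')$ is at least $c\kappa-C\kappa^2$ for small $\kappa$. Fixing $\kappa$ and using Lemma~\ref{lem:sub}, we get $\Phi(x_0,r)\ge c$ for all small $r$. So again $\Sigma_u=\partial\Omega\cup S$. \qed

\begin{thebibliography}{99}

\bibitem{Be} L. Beck, \emph{Boundary regularity results for variational integrals}, Q. J. Math. 62 (2011), 791--824.

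\bibitem{Be2} L. Beck, \emph{Boundary regularity for elliptic systems under a natural growth condition}, arXiv:1002.1935.

\bibitem{BDHS} V. B\"ogelein, F. Duzaar, J. Habermann and C. Scheven, \emph{Partial H\"older continuity for discontinuous elliptic problems with VMO-coefficients}, Proc. Lond. Math. Soc. 103 (2011), 371--404.

\bibitem{DKMS} C. De Filippis, J. Kristensen, G. Mingione and A. Strong, \emph{The singular set of minima of multiple integrals}, arXiv:2609.11546.

\bibitem{De} J.-P. Demailly, \emph{Complex Analytic and Differential Geometry}, online book, 2012.

\bibitem{DE} L. Diening and F. Ettwein, \emph{Fractional estimates for non-differentiable elliptic systems with general growth}, Forum Math. 20 (2008), 523--556.

\bibitem{DLSV} L. Diening, D. Lengeler, B. Stroffolini and A. Verde, \emph{Partial regularity for minimizers of quasiconvex functionals with general growth}, SIAM J. Math. Anal. 44 (2012), 3594--3616.

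\bibitem{DGK} F. Duzaar, J. F. Grotowski and M. Kronz, \emph{Partial and full boundary regularity for minimizers of functionals with nonquadratic growth}, J. Convex Anal. 11 (2004), 437--476.

\bibitem{DKM} F. Duzaar, J. Kristensen and G. Mingione, \emph{The existence of regular boundary points for non-linear elliptic systems}, J. Reine Angew. Math. 602 (2007), 17--58.

\bibitem{Ev} L. C. Evans, \emph{Quasiconvexity and partial regularity in the calculus of variations}, Arch. Ration. Mech. Anal. 95 (1986), 227--252.

\bibitem{Fo} M. Focardi, \emph{Semicontinuity of vectorial functionals in Orlicz--Sobolev spaces}, Rend. Istit. Mat. Univ. Trieste 29 (1997), 141--161.

\bibitem{FM} M. Foss and G. Mingione, \emph{Partial continuity for elliptic problems}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 25 (2008), 471--503.

\bibitem{Gi} E. Giusti, \emph{Direct Methods in the Calculus of Variations}, World Scientific, 2003.

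\bibitem{GSS} C. Goodrich, G. Scilla and B. Stroffolini, \emph{Partial regularity for minimizers of discontinuous quasiconvex integrals with general growth}, arXiv:2101.09472.

\bibitem{GT} A. Guerra and R. Tione, \emph{A singular minimizer of a smooth strongly polyconvex functional in two dimensions}, arXiv:2609.32404.

\bibitem{IVV} T. Iwaniec, G. Verchota and A. Vogel, \emph{The failure of rank-one connections}, Arch. Ration. Mech. Anal. 163 (2002), 125--169.

\bibitem{JM} J. Jost and M. Meier, \emph{Boundary regularity for minima of certain quadratic functionals}, Math. Ann. 262 (1983), 549--561.

\bibitem{KLS} A. A. Korenovskyy, A. K. Lerner and A. M. Stokolos, \emph{A note on the Gurov--Reshetnyak condition}, Math. Res. Lett. 9 (2002), 579--583.

\bibitem{KM06} J. Kristensen and G. Mingione, \emph{The singular set of minima of integral functionals}, Arch. Ration. Mech. Anal. 180 (2006), 331--398.

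\bibitem{KM07} J. Kristensen and G. Mingione, \emph{The singular set of Lipschitzian minima of multiple integrals}, Arch. Ration. Mech. Anal. 184 (2007), 341--369.

\bibitem{KM10} J. Kristensen and G. Mingione, \emph{Boundary regularity in variational problems}, Arch. Ration. Mech. Anal. 198 (2010), 369--455.

\bibitem{Mi} G. Mingione, \emph{The singular set of solutions to non-differentiable elliptic systems}, Arch. Ration. Mech. Anal. 166 (2003), 287--301.

\bibitem{OSS} J. Ok, G. Scilla and B. Stroffolini, \emph{Boundary partial regularity for minimizers of discontinuous quasiconvex integrals with general growth}, arXiv:2108.11796.

\bibitem{Si} L. Simon, \emph{Theorems on Regularity and Singularity of Energy Minimizing Maps}, Birkh\"auser, 1996.

\end{thebibliography}
\end{document}
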